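# Non-conic characteristic cycles for degenerating families of perverse sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a field of Laurent series or a $p$-adic field. To every $K$-constructible complex on a smooth complex projective variety we attach a Lagrangian cycle in the cotangent bundle, which in general is not conic. It extends the spectral cover of a pluriharmonic map to a Bruhat–Tits building, commutes with direct images, and degenerates to Kashiwara's cycle. For a perverse sheaf it is effective, detects the existence of a lattice, and bounds the cohomological amplitude. The main step is to prove that pluriharmonic maps to buildings are preserved by direct images under arbitrary algebraic morphisms.

## Introduction

Let $X$ be a smooth complex projective variety of dimension $d_X$. Monteiro Fernandes and Sabbah [MFS] studied twistor $\mathcal D$-modules through their solution complexes, which are families of perverse sheaves on $X$ parametrized by $S=\mathbb C^*$. The Riemann–Hilbert correspondence they initiated is now known for all regular relative holonomic modules [FMS]. It describes a family at the points of $S$, where the characteristic cycle is conic, but not at a puncture of $S$.

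For a twistor $\mathcal D$-module, the fibre at the puncture is part of the data. It is a Higgs sheaf, whose support in $T^*X$ is Lagrangian but not conic. By the theorems of Sabbah and Mochizuki [Sab, Mo], it is compatible with projective direct images. Our aim is to show that *every* family of perverse sheaves with a meromorphic singularity has a limit cycle of this kind, with the same functoriality. This holds in any characteristic, and also for $p$-adic coefficients.

A meromorphic family over a punctured disc gives a perverse sheaf over $\mathbb C((s))$. So let $K$ be either $k((s))$, for an arbitrary field $k$, or a finite extension of $\mathbb Q_p$. Let $O$ be its ring of integers, $\kappa$ its residue field and $\varpi$ a uniformizer, with $\log|\varpi|=-1$.

Let $L$ be a $K$-local system on a smooth connected variety $U$. We call a norm on $L$ *harmonic* if $L$ locally has a basis $(v_j)$ such that
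$$\Big\|\sum a_jv_j\Big\|_x=\max_j|a_j|e^{u_j(x)},$$
where the $u_j$ are pluriharmonic and the forms $2\partial u_j$ are logarithmic at infinity with purely imaginary residues (Definition 1.2). This is an equivariant pluriharmonic map, without singular points, to the building of $\mathrm{GL}_r(K)$.

**Proposition 1.** *An irreducible $K$-local system has a harmonic norm over a dense Zariski open set. The cycle $\sum_j[\operatorname{graph}2\partial u_j]$ does not depend on the norm.*

For local fields this is essentially due to Gromov–Schoen [GS], Brotbek–Daskalopoulos–Deng–Mese [BDDM] and Deng–Mese [DM]. The appendix deduces the case of $k((s))$ from theirs. For any $L$, the *spectral cycle* $\operatorname{Sp}(L)$ is the sum of the closures of these cycles over the Jordan–Hölder factors of $L$.

Harmonic norms are stable under pull-back. Our first main result concerns direct images. Let $L_{<t}\subset L$ be the sheaf of $O$-modules formed by the germs of norm $<e^t$.

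**Theorem 2.** *Let $f:U\to Y$ be any morphism of smooth connected varieties, and let $L$ be a local system on $U$ with a harmonic norm. Over a dense Zariski open subset of $Y$, the formula*
$$\log\|h\|_y=\inf\{t\mid h\text{ comes from }H^q_c(U_y,L_{<t})\},\qquad h\in H^q_c(U_y,L),$$
*defines a harmonic norm on $R^qf_!L$ for every $q$.*

A *Lagrangian cycle* is an integral combination of algebraic Lagrangian subvarieties of $T^*X$, not necessarily conic. The operations $f_*$ and $f^*$ on such cycles are recalled in Section 4.2. We write $\operatorname{CC}(F)$ for Kashiwara's cycle, normalized to be effective on perverse sheaves.

**Theorem 3.** *There is a unique way to attach a Lagrangian cycle $\operatorname{CC}_K(F)$ to each $F\in\mathsf D^{\rm b}_{\rm c}(X,K)$, for all smooth projective $X$, so that the following hold.*

- (a) *$\operatorname{CC}_K$ is additive in distinguished triangles.*
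- (b) *Over a dense Zariski open subset of $X$, $\operatorname{CC}_K(F)=\sum_q(-1)^{q+d_X}\operatorname{Sp}(\mathcal H^qF)$.*
- (c) *For any $f:X\to Y$, $\operatorname{CC}_K(Rf_*F)=f_*\operatorname{CC}_K(F)$. If $f$ is smooth, $\operatorname{CC}_K(f^{-1}G)=f^*\operatorname{CC}_K(G)$.*
- (d) *Under scaling of the fibres of $T^*X$, $\lim_{c\to0}c\cdot\operatorname{CC}_K(F)=\operatorname{CC}(F)$.*

*Moreover, $\operatorname{CC}_K$ is Zariski local on $X$, and Verdier duality acts on it by the antipodal map.*

Call $F$ *integral* if $F\simeq F_O\otimes_OK$ for some $F_O\in\mathsf D^{\rm b}_{\rm c}(X,O)$. For $K=k((s))$, this means that the family extends across $s=0$.

**Theorem 4.** *Let $F$ be a $K$-perverse sheaf on $X$.*

1. *The cycle $\operatorname{CC}_K(F)$ is effective.*
2. *It is conic if and only if $F$ is integral.*
3. *Let $Z(F)$ be the intersection of its support with the zero section. Then $H^i(X,F)=0$ for $|i|>\dim Z(F)$, where $\dim\emptyset=-1$.*

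**Example 5.** Let $Y$ be the space of monic polynomials $P$ of degree $n\ge2$ with distinct roots, and let $U=\{(x,P)\mid P(x)\ne0\}$. Let $L$ be the pull-back by $P(x)$ of the rank-one local system on $\mathbb C^*$ with monodromy $s\in k((s))$. Then $R^1f_!L$ is the reduced Burau representation of the braid group. Its spectral forms are $\frac{i}{2\pi}d\log c_j$, where $c_1,\dots,c_{n-1}$ are the critical values of $P$ (Section 4.1).

Spectral covers of maps to buildings go back to Katzarkov, Zuo and Eyssidieux (see [Ey], and [BBT] for the language of norms). Their role at the boundary of the character variety is discussed in [KNPS]. For complex local systems, Donagi, Pantev and Simpson [DPS] describe the spectral covers of direct images using twistor $\mathcal D$-modules. We know of no earlier result on higher direct images in the non-archimedean case.

Our proof uses microlocal sheaf theory in place of Hodge theory. The additional real variable is Tamarkin's [Ta]. Non-conic microsupports of sheaves over valuation rings, and of metrized objects, appear in work of Kuwagaki [Ku] and of Haiden–Katzarkov–Kontsevich–Pandit [HKKP]; those microsupports depend on the chosen metrization. Barcodes of normed complexes are studied in [UZ], and we use the Radon transform as Beilinson [Be] and Saito [Sai] do. The new point is a maximum principle: for a harmonic norm, the finite bars of the fibrewise barcode have constant length, so they cancel in the cotangent bundle.

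We construct cycles, not a category of non-archimedean twistor modules. We do not treat non-discrete valuations. They would be needed for essential singularities, such as that of a twistor family at the origin.

Section 1 contains the elementary theory of harmonic norms. Section 2 encodes them by constructible functions. Section 3 gives a local model for direct images, and Section 4 proves the three theorems.

## 1. Harmonic norms

### 1.1. Notation and preliminary results

Varieties are complex and quasi-projective, and $U$ is smooth and connected. A *good compactification* of $U$ is a smooth projective $X\supset U$ whose boundary $D$ is a simple normal crossing divisor. We identify the complex and real cotangent bundles by $\alpha\mapsto\operatorname{Re}\alpha$, so that $2\partial u$ corresponds to $du$.

In this section $K$ may be any non-archimedean valued field. Norms on finite-dimensional spaces are required to have an orthogonal basis, and they induce norms on exterior powers. A basis is orthogonal if and only if $\|v_1\wedge\dots\wedge v_r\|=\prod\|v_j\|$. If $K$ is complete and discretely valued, every ultrametric seminorm has an orthogonal basis, and any two norms have a common one. See [BE, §§1–2] for these facts.

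A closed algebraic $1$-form on $U$ is *tame* if its pull-back to any punctured disc, by a map meromorphic at the origin, has at most a simple pole with purely imaginary residue. A locally defined real pluriharmonic function $u$ is *tame* if $2\partial u$ is a branch of a tame form on a finite étale covering of $U$.

Suppose that $D=\{z_1\cdots z_b=0\}$ in local coordinates. The covering is locally dominated by an extraction of roots of $z_1,\dots,z_b$. Integrating, we find that every continuation of a tame function has the form
$$u=\sum_{\mu\le b}a_\mu\arg z_\mu+\operatorname{Re}h(z_1^{1/m},\dots,z_b^{1/m},z_{b+1},\dots,z_n),\tag{1.1}$$
with $a_\mu\in\mathbb R$ and $h$ holomorphic near $0$.

**Definition 1.2.** A family of norms on the stalks of $L$ is *harmonic* if $L$ locally has a basis $(v_j)$ which is orthogonal at every point, and for which the functions $u_j=\log\|v_j\|$ are tame. Such a basis is *adapted*, the $u_j$ are its *weights*, and the $2\partial u_j$ are the *spectral forms*.

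The weights do not depend on the adapted basis, up to order and up to constants in $\log|K^\times|$. Indeed, if $v'_j=\sum g_{ij}v_i$ is another one, then
$$\log|g_{ij}|+u_i\le u'_j,\qquad \sum u'_j=\log|\det g|+\sum u_i.$$
For a permutation $\sigma$ maximizing $\prod|g_{\sigma(j)j}|$, this forces $u'_j=u_{\sigma(j)}+\log|g_{\sigma(j)j}|$.

Harmonic norms are stable under pull-back, duality, tensor product and finite étale direct image. They always exist in rank one. Indeed, the decomposition $H^1(U,\mathbb C)=H^0(X,\Omega^1(\log D))\oplus\overline{H^0(X,\Omega^1)}$ shows that every class in $H^1(U,\mathbb R)$ is represented by the real part of a tame form.

**Lemma 1.3.** *Let $\psi:U\to\mathbb R$ be locally a maximum of finitely many tame functions, whose differentials are branches of finitely many fixed tame forms. Then $\psi$ is constant.*

*Proof.* The function $\psi$ is plurisubharmonic. Near a smooth point of $D$, its derivative with respect to $|z_1|$ is $O(|z_1|^{1/m-1})$ by (1.1), so $\psi$ is bounded there. It therefore extends as a plurisubharmonic function across the smooth part of $D$, and then across the rest, which has codimension at least two. Since $X$ is compact, it is constant. ∎

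**Lemma 1.4.** *Let $V,V'$ be constant local systems on a connected open set, with norms admitting adapted bases. Let $A:V\to V'$ be a linear map such that $x\mapsto\|\wedge^\ell A\|_x$ is constant for every $\ell$. Then there are adapted bases such that $Av_j=v'_j$ and $u'_j-u_j$ is constant for $j\le\operatorname{rk}A$, while $Av_j=0$ for $j>\operatorname{rk}A$.*

*Proof.* Assume $A\neq0$. We have $\log\|A\|=\max_{i,j}(\log|a_{ij}|+u'_i-u_j)$. A term which attains this constant at one point equals it everywhere, by the maximum principle. Suppose it is the term $(1,1)$.

Replace $v'_1$ with $Av_1$, and $v_j$ with $v_j-(a_{1j}/a_{11})v_1$ for $j>1$. The new bases are adapted, because the term $(1,1)$ is maximal at every point. Now $A=A_1\oplus A'$, where $A_1$ has rank one and $\|\wedge^{\ell+1}A\|=\|A_1\|\,\|\wedge^\ell A'\|$. We conclude by induction. ∎

### 1.2. Uniqueness and subobjects

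**Proposition 1.5.** *Two harmonic norms on $L$ have the same spectral forms.*

*Proof.* Let $A$ be the identity of $L$, from the first norm to the second. Each function $\log\|\wedge^\ell A\|$ is constant by Lemma 1.3, so Lemma 1.4 applies. ∎

**Proposition 1.6.** *Let $K$ be complete and discretely valued, and let $K'$ be a valued extension. Let $L'$ be a $K'$-local system with a harmonic norm, and let $L\subset L'$ be a $K$-local system of finite rank. Then the induced norm on $L$ is harmonic.*

*If $K'=K$, then locally some adapted basis of $L$ extends to one of $L'$. In particular the quotient norm is harmonic, and the weights of $L'$ are those of $L$ together with those of $L'/L$.*

*Proof.* Take an adapted basis of $L'$. The absolute value of each coordinate is a seminorm on $L$, which we diagonalize over $K$. Locally we obtain
$$\|v\|=\max_m|\lambda_m(v)|e^{u_m},$$
with finitely many $K$-linear forms $\lambda_m$, and with functions $u_m$ which are weights of $L'$ up to constants.

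Let $r=\operatorname{rk}L$. For a flat generator $w$ of $\wedge^rL$, it follows that
$$\log\|w\|=\max_{|I|=r}\big(\log|\lambda_I(w)|+u_I\big),\qquad \lambda_I=\bigwedge_{m\in I}\lambda_m,\quad u_I=\sum_{m\in I}u_m.$$
Compare this with a harmonic norm on the rank-one local system $\wedge^rL$. By Lemma 1.3, $\log\|w\|$ is pluriharmonic. Hence a single $I$ attains the maximum throughout a connected neighbourhood.

Let $(v_i)_{i\in I}$ be the basis of $L$ dual to $(\lambda_i)_{i\in I}$. Cramer's rule gives $|\lambda_m(v_i)|e^{u_m}\le e^{u_i}$ for all $m$. So this basis is adapted, with weights $u_i$. If $K'=K$, take the coordinates themselves for the $\lambda_m$, and complete $(v_i)$ by the basis vectors of $L'$ with index outside $I$. ∎

## 2. The jump function of a constructible complex

From now on, $K$ is as in the introduction. Proposition 1 is proved in the appendix, independently of Sections 2–4.

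### 2.1. Constructible functions

Set $\mathbb T=\mathbb R/\mathbb Z$. For a variety $X$, let $\mathrm{CF}(X)$ be the group of functions $X\times\mathbb T\to\mathbb Z$ whose extension by zero to $\overline X\times\mathbb T$ is subanalytically constructible, for a projective compactification $\overline X$. A morphism $f$ induces a pull-back $f^*$ and a pushforward $f_!$, the latter by Euler integration along the fibres [KS, §9.7].

**Definition 2.1.** A function $\varphi\in\mathrm{CF}(X)$ is *negligible*, written $\varphi\equiv0$, if some nonzero multiple of $\varphi$ is a sum of a function right-continuous in $t$ and of functions $\psi(x,t)-\psi(x,t-c)$, with $\psi\in\mathrm{CF}(X)$ and $c\in\mathbb T$.

A function is right-continuous if and only if its Euler integral over every interval $\{x\}\times[t,t')$ vanishes. By Fubini's theorem, negligible functions are therefore stable under $f_!$, as well as under $f^*$. In particular, negligibility can be checked on the pieces of a partition of $X$.

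If $u:U\to\mathbb T$ is locally tame, let $\delta_u$ be the indicator function of its graph. It belongs to $\mathrm{CF}(U)$ by (1.1).

**Lemma 2.2.** *Let $\varphi\in\mathrm{CF}(U)$, and let $\nu:U'\to U$ be a connected finite étale covering. Assume that $\nu^*\varphi=\sum m_a\delta_{u_a}$, with $\sum m_a[\operatorname{graph}du_a]=0$. Then $\varphi\equiv0$.*

*Proof.* The function $\nu^*\varphi$ is a combination of differences $\delta_u-\delta_{u+c}$, and $\nu_!\nu^*\varphi=(\deg\nu)\varphi$. ∎

For $L$ with a harmonic norm, the weights modulo $\mathbb Z$ become single-valued on a finite étale covering. They define the *jump function*
$$\varphi_L=\sum_j\delta_{u_j}\in\mathrm{CF}(U).$$
By Proposition 1.5 and Lemma 2.2, its class modulo negligible functions does not depend on the norm.

Let $F\in\mathsf D^{\rm b}_{\rm c}(X,K)$. By Proposition 1 and Noetherian induction, $X$ has a partition into smooth connected subvarieties on which the $\mathcal H^qF$ are local systems whose Jordan–Hölder factors have harmonic norms. Let $J(F)$ be the sum of the jump functions of all these factors, extended by zero and counted with the sign $(-1)^q$.

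By Proposition 1.6, the class of $J(F)$ is unchanged when the partition is refined. It is thus well defined, additive in distinguished triangles, and compatible with pull-back.

### 2.2. A microsupport estimate

Let $X$ be smooth and projective. Write $(x,t;\xi,\tau)$ for the points of $T^*(X\times\mathbb R)$ or $T^*(X\times\mathbb T)$. We call a complex $\mathcal F$ on either space *holonomic* if it is $\mathbb R$-constructible and
$$\operatorname{SS}(\mathcal F)\subset\{\tau\ne0,\ (x,-\xi/\tau)\in\Lambda\}\cup\{\tau=0,\ (x,\xi)\in\Lambda_0\},\tag{2.3}$$
where $\Lambda,\Lambda_0\subset T^*X$ are closed, algebraic and isotropic, and $\Lambda_0$ is conic.

A morphism $f:X\to Y$ gives the correspondence
$$T^*X\xleftarrow{\ f_d\ }X\times_YT^*Y\xrightarrow{\ f_\pi\ }T^*Y.$$
The two symplectic forms have the same pull-back, so $f_\pi f_d^{-1}$ preserves isotropic sets. Hence $Rf_*$ preserves holonomic complexes [KS, Props. 5.4.4 and 8.4.8].

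**Lemma 2.4.** *Let $L$ have a harmonic norm on $U$, and let $j:U\hookrightarrow X$ be a good compactification. Let $\mathcal F$ be a sheaf of $O$-modules or $\mathbb Q$-vector spaces on $U\times\mathbb R$, with finitely generated stalks. Assume that its microsupport lies in the union of the zero section and the conormal bundles of the hypersurfaces $t\in u_i+\mathbb Z$.*

*Then $j_!\mathcal F$ is holonomic. If $\tau\le0$ on $\operatorname{SS}(\mathcal F)$, the same holds on $\operatorname{SS}(j_!\mathcal F)$.*

*Proof.* By (1.1), the union of these conormal bundles is subanalytic in $T^*(X\times\mathbb R)$. So $\mathcal F$ is locally constant along a subanalytic stratification of $X\times\mathbb R$ [KS, Cor. 8.3.22 and Prop. 8.4.1], and $j_!\mathcal F$ is $\mathbb R$-constructible.

Let $\theta:T^*X\to T^*X(\log D)$ be the natural map, and let $\Sigma\subset T^*X(\log D)$ be the closure of the graphs of the spectral forms. By (1.1), $\Sigma$ is finite over $X$, and over $\{z_\mu=0\}$ its $dz_\mu/z_\mu$-coordinate is purely imaginary. Set
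$$\Lambda=\theta^{-1}(\Sigma),\qquad\Lambda_0=\theta^{-1}(0).$$
The set $\Lambda_0$ is the union of the conormal bundles of the strata of $(X,D)$. Over the stratum $z_1=\dots=z_b=0$, the set $\Lambda$ lies in finitely many translates of the conormal bundle by closed forms $dh(0,z_{b+1},\dots,z_n)$. Both sets are therefore isotropic.

Locally, $j_!\mathcal F$ is the increasing union of the sheaves $\mathcal F_\varepsilon$, where $\mathcal F_\varepsilon$ is the extension by zero from $\{|z_\mu|>\varepsilon\text{ for all }\mu\le b\}$. The microsupport of a filtered colimit lies in the closure of the union of the microsupports [KS, Ex. V.7]. So each point of $\operatorname{SS}(j_!\mathcal F)$ is a limit of points of $\operatorname{SS}(\mathcal F_\varepsilon)$ with $\varepsilon\to0$. By [KS, Prop. 5.4.14], these points satisfy
$$\xi=-\tau\alpha+\sum_\mu c_\mu\,dz_\mu/z_\mu,\qquad\alpha\in\Sigma_x,\quad c_\mu\in\mathbb R,$$
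where $c_\mu=0$ unless $|z_\mu|=\varepsilon$, and where $\tau$ is a value taken on $\operatorname{SS}(\mathcal F)$.

Along a convergent sequence with $|z_\mu|=\varepsilon\to0$, the $dz_\mu/z_\mu$-coordinate of $\xi$ tends to zero. So does the real part of that of $\alpha$. Hence $c_\mu\to0$. The limit point thus satisfies $\theta(\xi)\in-\tau\Sigma_x$, which is (2.3). ∎

## 3. Direct images of the sheaf of balls

### 3.1. A splitting lemma

The next lemma is a version for complexes of the local splitting of Stokes filtrations.

**Lemma 3.1.** *Let $g_a$ be finitely many real analytic functions near $0\in\mathbb R^n$, with $g_a(0)=0$ and with pairwise distinct $dg_a(0)$. Let $\mathcal A$ be an $\mathbb R$-constructible complex of $\kappa$-vector spaces near the origin of $\mathbb R^n\times\mathbb R$, which vanishes at the points $(0,t)$ with $t<0$. Assume that $\operatorname{SS}(\mathcal A)$ lies in the union of the zero section and the sets*
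$$N_a=\{(y,g_a(y);\,c(dg_a-dt))\mid c>0\}.$$
*Then near the origin $\mathcal A\simeq\bigoplus_aH_a\otimes\kappa_{\{t>g_a\}}$, for some graded vector spaces $H_a$.*

*Proof.* We use induction on the number of functions. If there are none, $\mathcal A=0$.

Choose $a$ and linear coordinates so that $\partial_1g_a(0)<\partial_1g_b(0)$ for all $b\neq a$. Replacing $t$ with $t-g_a$, we may assume that $g_a=0$ and $\partial_1g_b>0$. Choose a box $W=(-\varepsilon,\varepsilon)\times B'\times(-\eta,\eta)$ such that $g_b>\eta$ on $W^+=W\cap\{y_1>\varepsilon/2\}$ for all $b\ne a$.

The complex $\mathcal A$ vanishes below all the graphs, and $\tau\le0$ on its microsupport. Hence $\mathcal A|_{W^+}\simeq H_a\otimes\kappa_{\{t>0\}}$ for some $H_a$. Over $W\cap\{t>0\}$ we have $\xi_1\ge0$ on $\operatorname{SS}(\mathcal A)$. By propagation [KS, Props. 5.2.3 and 3.5.3], the restriction
$$R\Gamma(W\cap\{t>0\},\mathcal A)\longrightarrow R\Gamma(W^+\cap\{t>0\},\mathcal A)=H_a$$
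is an isomorphism. Its inverse gives a morphism $H_a\otimes\kappa_{\{t>0\}}\to\mathcal A$ on $W$, which is an isomorphism on $W^+$.

The microsupport of its cone $\mathcal A'$ misses $N_a$ over $W^+$. It then misses $N_a$ over $W$, by involutivity [KS, Prop. 6.5.2 and Th. 6.5.4]. By induction, $\mathcal A'$ is a sum of the required form over the $b\ne a$.

It remains to split the triangle. The stalk at the origin of $R\mathcal Hom(\kappa_{\{t>g_b\}},\kappa_{\{t>g_a\}})$ is the cohomology of $\{t>g_b\}$ relative to $\{g_b<t\le g_a\}$, in a small ball. Both sets are nonempty and contractible, since $t-g_a$ and $t-g_b$ are part of a coordinate system. So this stalk is zero. ∎

### 3.2. The sheets of a direct image

Let $f:U\to Y$ and $L$ be as in Theorem 2. The *sheaf of balls* $\mathcal B$ is the subsheaf of the pull-back of $L$ to $U\times\mathbb R$ whose restriction to $U\times\{t\}$ is $L_{<t}$. Locally it is an iterated extension of a constant sheaf and of sheaves $\kappa_{\{t>u_i+n\}}$. So Lemma 2.4 applies to it, with $\tau\le0$. Extending $f$ to good compactifications, we see that $Rf_!\mathcal B$ is the restriction of a holonomic complex on $\overline Y\times\mathbb R$, again with $\tau\le 0$.

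Choose a bounded resolution $\mathcal K$ of $\mathbb Z_U$ by flat $f$-soft sheaves [KS, §3.1], and pull it back to $U\times\mathbb R$. Then
$$C=f_!(L\otimes\mathcal K),\qquad\mathcal G=f_!(\mathcal B\otimes\mathcal K)$$
represent $Rf_!L$ and $Rf_!\mathcal B$, and $\mathcal G$ is a subcomplex of the pull-back of $C$. Its stalks form an increasing exhaustive filtration of $C_y$, with
$$\mathcal G_{y,t-1}=\varpi\,\mathcal G_{y,t},\qquad H^q(\mathcal G_{y,t})=H^q_c(U_y,L_{<t}).\tag{3.2}$$
For $t\le t'$, the inclusion coincides with the composite $\mathcal G_{y,t}\xleftarrow{\sim}R\Gamma(\{y\}\times[t,t'],\mathcal G)\to\mathcal G_{y,t'}$. It can therefore be computed in the derived category.

Let $\Lambda,\Lambda_0$ be as in (2.3) for $\mathcal G$. Choose a dense Zariski open set $Y^\circ\subset Y$ over which $\Lambda$ is finite étale and $\Lambda_0$ lies in the zero section.

**Lemma 3.3.** *There are a finite étale covering $Y'\to Y^\circ$ and a locally tame function $Y'\to\mathbb T$ with the following properties. Call its local real-valued branches on $Y^\circ$ the* sheets.

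1. *Over $Y^\circ$ and off the zero section, $\operatorname{SS}(\mathcal G)$ is the union over the sheets $g$ of the sets $\{t=g,\ (\xi,\tau)\in\mathbb R_{>0}(dg,-1)\}$.*
2. *Two distinct sheets with the same value at a point have distinct differentials there.*

*Proof.* Locally on $Y^\circ$, the set $\Lambda$ is a disjoint union of graphs of differentials of pluriharmonic functions $g$. By involutivity, $\operatorname{SS}(\mathcal G)\cap\{\tau=-1\}$ is a union of leaves $\{\xi=dg,\ t=g+c\}$. The constants $c$ which occur form a locally finite set, because the microsupport is subanalytic and Lagrangian. This set is stable under $\mathbb Z$ by (3.2).

Let $Y'$ be the quotient of $\operatorname{SS}(\mathcal G)\cap\{\tau=-1\}$ by $\mathbb Z$, over $Y^\circ$. It is a finite covering of a union of components of $\Lambda|_{Y^\circ}$, so it is algebraic. It carries the function $t:Y'\to\mathbb T$, and $2\partial t$ is the pull-back of the tautological form.

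Only tameness remains to be checked. The image of $Y'$ in $\overline Y\times\mathbb T$ is subanalytic, with finite fibres over $Y^\circ$. Consider a punctured disc in $Y'$, meromorphic at the origin. Along each radius, $t$ is a continuous branch of a subanalytic curve, so it has a limit at the origin. This excludes both a pole of order at least two and a residue with nonzero real part. ∎

### 3.3. The local model

**Proposition 3.4.** *Each $y_0\in Y^\circ$ has a neighbourhood $B$ on which there exist:*

- *a bounded complex $(V,d)$ of finite-dimensional $K$-vector spaces, with a quasi-isomorphism $\iota:V\to C|_B$;*
- *norms $\|\cdot\|_y$ on the $V^q$, for $y\in B$, with adapted bases whose weights are sheets, and with $\|d\|_y<1$.*

*They can be chosen so that, for all $y\in B$ and $t\le t'$, the diagram*
$$H^*(V_{y,<t})\to H^*(V_{y,<t'})\to H^*(V)$$
*is isomorphic to $H^*(\mathcal G_{y,t})\to H^*(\mathcal G_{y,t'})\to H^*(C_y)$, the last terms being identified by $\iota$.*

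*Proof.* *Step one: a minimal complex.* Choose an increasing sequence $(t_j)_{j\in\mathbb Z}$ with $t_{j+m}=t_j+1$, for some $m\ge2$. We require that no $t_j$ be the value of a sheet at $y_0$, and that each interval $(t_{j-1},t_j)$ contain at most one such value. Take $B$ connected and so small that no sheet takes a value $t_j$ on $B$.

The periodic chain $(\mathcal G_{y_0,t_j})_j$ is a complex of modules over the Iwahori order in $M_m(O)$. Its cohomology is bounded and finitely generated. This order is hereditary and semiperfect, its finitely generated projective modules are the periodic chains of lattices, and its radical shifts a chain by one step.

A minimal projective resolution is therefore a bounded complex $V$ of finite-dimensional $K$-vector spaces, with lattices satisfying
$$V_{j-1}\subset V_j,\qquad V_{j-m}=\varpi V_j,\qquad dV_j\subset V_{j-1}.$$
It comes with a chain map $\iota:V\to C_{y_0}$ inducing quasi-isomorphisms $V_j\to\mathcal G_{y_0,t_j}$.

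After shrinking $B$, the map $\iota$ extends over $B$ and sends $V_j$ into $\mathcal G_{y,t_j}$ for all $y\in B$. These maps are still quasi-isomorphisms, since the cohomology of $\mathcal G$ is locally constant along $B\times\{t_j\}$.

*Step two: the weights.* Fix $j\in\{1,\dots,m\}$. The quotients $\mathcal A_{y,t}=\mathcal G_{y,t}/\mathcal G_{y,t_{j-1}}$ form a complex of sheaves of $\kappa$-vector spaces, for $t_{j-1}<t<t_j+\eta$ with $\eta$ small. Let $g_a$ be the sheets with values in $(t_{j-1},t_j)$. Lemma 3.1 applies to $\mathcal A$ at their common value over $y_0$.

Shrinking $B$ again, we obtain a decomposition, independent of $y$,
$$V_j/V_{j-1}\simeq H^*(\mathcal A_{y,t_j})=\bigoplus_aH_a.$$
Moreover, for $t_{j-1}<t\le t_j$,
$$H^*(\mathcal A_{y,t})\to H^*(\mathcal A_{y,t_j})\ \text{ is injective, with image }\bigoplus_{g_a(y)<t}H_a.\tag{3.5}$$

Lift a homogeneous basis of each $H_a$ to $V_j$, and give these vectors the weight $g_a$. As $j$ runs from $1$ to $m$, this yields a $K$-basis of $V$, which we declare orthogonal. Then $V_{y,<t_j}=V_j$ for all $y\in B$. The inclusion $dV_j\subset V_{j-1}$ gives $\|d\|_y<1$.

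*Step three: comparison at a point $y$.* Let $E$ be the set of real numbers congruent modulo $\mathbb Z$ to $t$, to $t'$ or to some $t_j$. For a basis vector $v\in V_j$ of weight $g_a$, let $t_v$ be the least element of $E$ greater than $g_a(y)$. By (3.5) there is $h(v)\in\mathcal G_{y,t_j}$ with
$$\iota(v)-dh(v)\in\mathcal G_{y,t_v}.$$

Extend $h$ linearly and set $\iota'=\iota-dh-hd$. Since $hd(v)\in\mathcal G_{y,t_{j-1}}$, the map $\iota'$ sends $V_{y,<c}$ into $\mathcal G_{y,c}$ for every $c\in E$.

Suppose $t_{j-1}<c\le t_j$. On $V_{j-1}$, the map $\iota'$ is homotopic to $\iota$, so it is a quasi-isomorphism to $\mathcal G_{y,t_{j-1}}$. The induced map $V_{y,<c}/V_{j-1}\to\mathcal A_{y,c}$ is a quasi-isomorphism by (3.5). Hence $V_{y,<c}\to\mathcal G_{y,c}$ is one too, for every $c\in E$. Finally, $\iota'$ and $\iota$ agree on $H^*(V)$. ∎

## 4. Proof of the main results

### 4.1. Proof of Theorem 2

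We prove at the same time that
$$f_!\varphi_L\equiv\sum_q(-1)^q\varphi_{R^qf_!L}\quad\text{over }Y^\circ.\tag{4.1}$$

Let $V$ be a local model as in Proposition 3.4, and fix $y$. Gaussian elimination, as in Lemma 1.4, splits $(V,\|\cdot\|_y)$ orthogonally into one-term complexes and two-term complexes $Kv\to K\,dv$. The *length* of a two-term summand is $\log\|v\|_y-\log\|dv\|_y>0$. If $\beta_1(y)\le\beta_2(y)\le\cdots$ are the lengths occurring in $d^q$, then
$$\log\|\wedge^\ell d^q\|_y=-\beta_1(y)-\dots-\beta_\ell(y),\qquad\ell\le\operatorname{rk}d^q.$$

These lengths do not depend on the local model. Indeed, let $T_t$ be the torsion submodule of $H^{q+1}(\mathcal G_{y,t})$. Computing summand by summand with Proposition 3.4, we get
$$\int_0^1\operatorname{length}\,\operatorname{im}(T_t\to T_{t+c})\,dt=\sum_i\max(\beta_i(y)-c,0)\qquad(c\ge0).$$
So the functions $\log\|\wedge^\ell d^q\|$ glue to functions on all of $Y^\circ$.

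Locally, each of them is a maximum of integral combinations of sheets plus constants, with one term for each nonzero minor of $d^q$. By Lemmas 3.3 and 1.3, *they are constant*.

We can now apply Lemma 1.4 over $B$, first to each $d^q$ and then to each isometric inclusion $\operatorname{im}d^{q-1}\subset\ker d^q$. It shows that the quotient norm on $H^q(V)$ has an adapted basis whose weights are sheets. By Proposition 3.4, this quotient norm is the norm in the statement. This proves Theorem 2.

The same argument shows that
$$\sum_q(-1)^q\big(\varphi_{V^q}-\varphi_{H^q(V)}\big)\ \text{ is a sum of terms }\pm(\delta_g-\delta_{g+\beta}),\ \ \beta\text{ constant}.\tag{4.2}$$

Put $\psi=\sum_q(-1)^q\varphi_{V^q}$, and let $t<t'\le t+1$. The Euler integrals of $\psi$ and of $f_!\varphi_L$ over $\{y\}\times[t,t')$ both equal $\chi_c(U_y,L_{<t'}/L_{<t})$. For $\psi$ this is Proposition 3.4, and for $f_!\varphi_L$ it is Fubini's theorem. Therefore
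$$\psi(y,t)=f_!\varphi_L(y,t)-f_!\varphi_L(y,t^+).$$
So $\psi$ is globally defined, lies in $\mathrm{CF}(Y^\circ)$, and satisfies $\psi\equiv f_!\varphi_L$.

Distinct sheets meet in nowhere dense sets, so the function (4.2) has a well-defined, locally constant coefficient along each sheet. Lemma 2.2, applied to a covering which trivializes $Y'$, shows that it is negligible. This proves (4.1). ∎

**Corollary 4.3.** *For any morphism of varieties $f:X\to Y$ and any $F\in\mathsf D^{\rm b}_{\rm c}(X,K)$, we have $J(Rf_!F)\equiv f_!J(F)$.*

*Proof.* Both sides are additive and commute with base change. By Noetherian induction, it suffices to prove the formula over some nonempty open subset of $Y$. By additivity, we may take for $F$ the extension by zero of a local system with a harmonic norm. This case is (4.1). ∎

In Example 5, the spectral form of $L$ is $\frac i{2\pi}d\log P(x)$. Its residues along the boundary of $U$ in $\mathbb P^1\times Y$ are nonzero. So, over $Y$, the set $\Lambda$ of Lemma 2.4 is the graph of this form. Its image under $f_\pi f_d^{-1}$ consists of the $n-1$ forms $\frac i{2\pi}d\log c_j$, which are distinct and transitively permuted by monodromy. Since $R^1f_!L$ has rank $n-1$, each occurs exactly once.

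### 4.2. Construction of the cycle

Let $X$ and $Y$ be smooth and projective, and let $f:X\to Y$. For a Lagrangian cycle $A$ on $T^*X$, set
$$f_*A=f_{\pi*}f_d^!A,$$
where $f_d^!$ is the refined Gysin map [Fu]. This is a class of dimension $d_Y$ on an isotropic set, so it is a well-defined cycle. For a Lagrangian cycle $A$ on $T^*Y$ such that $f_d$ is proper on $f_\pi^{-1}|A|$, set
$$f^*A=(-1)^{d_X-d_Y}f_{d*}f_\pi^!A.$$

A function $\varphi\in\mathrm{CF}(X)$ has a characteristic cycle $\operatorname{CC}(\varphi)$, which is a conic subanalytic cycle of dimension $2d_X+1$ in $T^*X\times T^*\mathbb T$ [KS, §9.7]. Intersect it with $\{\tau=-1\}$ and push forward along $\mathbb T$. The result is a subanalytic cycle $\mathbf c(\varphi)$ of real dimension $2d_X$ in $T^*X$. We choose orientations so that
$$\mathbf c(\psi(x)\delta_0)=\operatorname{CC}(\psi)$$
for every algebraically constructible function $\psi$ on $X$.

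The construction is local on $X$. Replacing $\varphi$ with $\varphi(x,t-v(x))$, for a real analytic $v$, translates $\mathbf c(\varphi)$ by $dv$.

**Lemma 4.4.** *If $\varphi\equiv0$, then $\mathbf c(\varphi)=0$.*

*Proof.* The group of cycles is torsion-free, and $\mathbf c$ is invariant under rotations of $\mathbb T$. So we may assume that $\varphi$ is right-continuous. By cell decomposition, $\varphi$ is then a combination of indicator functions of subanalytic bands $\{x\in W,\ g(x)\le t<h(x)\}$.

For a sheaf with compact support, the condition $\operatorname{SS}\subset\{\tau\ge0\}$ is invariance under convolution with a half-line [KS, Props. 3.5.4 and 5.2.3]. It can therefore be checked on each line $\{x\}\times\mathbb R$. The constant sheaves on the bands satisfy it, so their microsupports miss $\{\tau=-1\}$. ∎

**Lemma 4.5.** *Let $\varphi$ be the stalkwise Euler characteristic of a holonomic complex of $\mathbb Q$-vector spaces on $X\times\mathbb T$, with $\Lambda,\Lambda_0$ as in (2.3).*

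1. *The cycle $\mathbf c(\varphi)$ is a Lagrangian cycle.*
2. *Its formation commutes with pushforward, and with pull-back by morphisms which are non-characteristic for $\Lambda_0$.*
3. *Its limit under scaling is $\operatorname{CC}(\int_{\mathbb T}\varphi\,d\chi)$.*

*Proof.* (1) A cycle of real dimension $2d_X$ supported in $\Lambda$ is a combination of the components of $\Lambda$ of complex dimension $d_X$.

(2) By [KS, Props. 9.4.2 and 9.4.3], $\operatorname{CC}$ commutes with proper pushforward and with non-characteristic pull-back. Both operations consist of a Gysin map and a proper pushforward in Borel–Moore homology, along the cotangent correspondence.

On $\{\tau=-1\}$, the correspondence of $f\times\mathrm{id}_{\mathbb T}$ is the product of that of $f$ with $\mathbb T$. So these operations commute with slicing and with pushforward along $\mathbb T$. They agree with the algebraic operations by [Fu, Ch. 19]. The signs involved depend only on the dimensions. They can be read on the functions $\psi(x)\delta_0$, for which the assertion is the usual functoriality of Kashiwara's cycle.

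(3) Let $A$ be the pushforward of $\operatorname{CC}(\varphi)$ to $T^*X\times\mathbb R_\tau$. By the pushforward formula for $X\times\mathbb T\to X$, its Gysin restriction to $\tau=0$ is $\operatorname{CC}(\int_{\mathbb T}\varphi\,d\chi)$. This restriction is also the boundary of the chain $A|_{\tau<0}$. The two agree as cycles, because they are supported in $\Lambda_0$, which has real dimension at most $2d_X$.

By conicity, $A|_{\tau<0}$ is swept out by the cycles obtained by scaling $\mathbf c(\varphi)$ by $-\tau$. Its boundary is their limit. ∎

We now define
$$\operatorname{CC}_K(F)=\mathbf c(J(F)).$$
This is well defined by Lemma 4.4.

A jump function $\varphi_L$ is the Euler characteristic of a sheaf which is locally $\bigoplus_j\mathbb Q_{\{t=u_j\}}$. Apply Lemma 2.4 on a good compactification of each stratum mapping to $X$, and push forward. This shows that Lemma 4.5 applies to $J(F)$.

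Properties (a) and (b) of Theorem 3, and locality, are clear from the construction. Property (c) follows from Corollary 4.3, the compatibility of $J$ with pull-back, and Lemma 4.5(2). Property (d) follows from Lemma 4.5(3), because $\int_{\mathbb T}\varphi_L\,d\chi=\operatorname{rk}L$.

### 4.3. End of the proof of Theorem 3

Let $\mathbb P$ be a projective space of dimension $N\geq1$, and let $\mathbb P^\vee$ be its dual. Let $p:Q\to\mathbb P$ and $q:Q\to\mathbb P^\vee$ be the projections of the incidence variety. For a Lagrangian cycle $A$ on $T^*\mathbb P$, set $\mathcal R(A)=(-1)^{N-1}q_*p^*A$.

The subbundles $p^*T^*\mathbb P$ and $q^*T^*\mathbb P^\vee$ of $T^*Q$ meet transversally along a line bundle. Off the zero sections, this line bundle maps isomorphically onto both $T^*\mathbb P$ and $T^*\mathbb P^\vee$. So, off the zero sections, $\mathcal R$ is transport by an isomorphism $\Phi$, the Legendre transform. The base point of $\Phi(x,\xi)$ is the hyperplane $\gamma(x,\xi)$ through $x$ with tangent space $\ker\xi$.

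For $F\in\mathsf D^{\rm b}_{\rm c}(\mathbb P,K)$, let $\mathcal V^i$ be the local system $H\mapsto H^i(H,F|_H)$ on a dense open subset of $\mathbb P^\vee$. Properties (b) and (c) give
$$\mathcal R(\operatorname{CC}_K(F))=\sum_i(-1)^{i+1}\operatorname{Sp}(\mathcal V^i)\quad\text{over a dense open subset of }\mathbb P^\vee.\tag{4.6}$$

**Lemma 4.7.** *Let $e:X\hookrightarrow\mathbb P$ be the embedding given by the square of a very ample line bundle. If $\Lambda\subset T^*X$ is an irreducible Lagrangian subvariety which is not conic, then $\Phi(e_*\Lambda)$ dominates $\mathbb P^\vee$.*

*Proof.* The variety $e_*\Lambda$ is irreducible of dimension $N$. So it suffices to find an isolated point in some fibre of $\gamma|_{e_*\Lambda}$.

Choose a smooth point $(x,\xi)$ of $\Lambda$ where the Euler vector is not tangent to $\Lambda$. A general Lagrangian subspace containing this vector is transversal to $\Lambda$. It is also the tangent space at $(x,\xi)$ to the conormal bundle of a germ of hypersurface, and it depends only on the $2$-jet of that germ.

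Our linear system generates $2$-jets, so we may take the germ to be a hyperplane section $X\cap H$. The fibre of $\gamma$ over $H$ is then locally $\Lambda\cap T^*_{X\cap H}X$, in which $(x,\xi)$ is isolated. ∎

Consider any assignment satisfying (a)–(d). By Lemma 4.7, formula (4.6) for $e_*F$ determines the multiplicity of every non-conic component of $\operatorname{CC}_K(F)$. The difference of two such assignments is therefore conic, and it vanishes by (d). This proves uniqueness.

The spectral forms of $L^\vee$ are the opposites of those of $L$. It follows that the antipodal image of $\operatorname{CC}_K(\mathbf DF)$, as a function of $F$, also satisfies (a)–(d). By uniqueness, it equals $\operatorname{CC}_K(F)$. ∎

### 4.4. Proof of Theorem 4

We use the weak Lefschetz theorem in the following form. Let $F$ be perverse on $\mathbb P$, and let $H$ be a general hyperplane. Then $F_H=F|_H[-1]$ is perverse. The restriction $H^i(\mathbb P,F)\to H^i(H,F|_H)$ is bijective for $i<-1$ and injective for $i=-1$. The Gysin map $H^i(H,F|_H)\to H^{i+2}(\mathbb P,F)$ is bijective for $i>-1$.

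*Proof of (1).* For the perverse sheaf $e_*F$, the local systems $\mathcal V^i$ with $i\ne-1$ are constant. Their spectral cycles lie in the zero section. Since $\operatorname{Sp}(\mathcal V^{-1})$ is effective, (4.6) and Lemma 4.7 show that the non-conic components of $\operatorname{CC}_K(F)$ have positive multiplicity.

To reach the other components, let $M$ be the rank-one local system on $\mathbb C^*$ with monodromy $\varpi$, and let $j:\mathbb C^*\hookrightarrow\mathbb P^1$. The complex $F'=F\boxtimes j_!M[1]$ is perverse on $X\times\mathbb P^1$. Tensoring with $M$ adds $-\arg z/2\pi$ to all weights. Hence, over $X\times\mathbb C^*$,
$$\operatorname{CC}_K(F')=\operatorname{CC}_K(F)\times\Big[\operatorname{graph}\frac{i}{2\pi}\frac{dz}{z}\Big].$$
No component of this cycle is conic. So all its multiplicities are positive, by the first part applied to $F'$. ∎

*Proof of (2).* If $F$ is integral, the local systems used to define $J(F)$ have lattices. These give harmonic norms with integer weights, so $J(F)=\chi(F)\delta_0$ and $\operatorname{CC}_K(F)=\operatorname{CC}(F)$.

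Conversely, assume that $\operatorname{CC}_K(F)$ is conic. By (1) and additivity, the same holds for each simple constituent $\mathrm{IC}(W,L)$ of $F$. Near a general point of $W$, the cycle of this constituent consists of the covectors whose restriction to $W$ is a spectral form of $L$. So these forms vanish. The weights are then locally constant, and the unit balls form a local system of lattices in $L$.

Deligne's formula for $\mathrm{IC}(W,L)$ involves only direct images and truncations, so $\mathrm{IC}(W,L)$ is integral. Integral complexes are stable under extensions, because $\operatorname{Hom}(F_O,G_O)\otimes K=\operatorname{Hom}(F_O\otimes K,G_O\otimes K)$. Hence $F$ is integral. ∎

*Proof of (3).* A closed embedding changes neither $Z(F)$ nor the cohomology. So we assume that $X=\mathbb P$ and use induction on $N$, the case $N=0$ being trivial. Set $z=\dim Z(F)$. Since $Z(\mathbf DF)=Z(F)$, it suffices to treat the degrees $i\le0$.

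A general hyperplane $H$ is non-characteristic for a given conic isotropic set. By Lemma 4.5(2), a point of $Z(F_H)$ is therefore the base point of a covector in $|\operatorname{CC}_K(F)|$ which is conormal to $H$. If this covector is zero, the point lies in $Z(F)\cap H$. Otherwise the covector lies in the fibre of $\gamma$ over $H$. This fibre is finite for general $H$, because $|\operatorname{CC}_K(F)|$ has dimension $N$. Thus
$$\dim Z(F_H)\le\max(z-1,0).$$
By induction and the weak Lefschetz theorem, $H^i(\mathbb P,F)=0$ for $i<-\max(z,1)$. This settles the case $z\ge1$.

Assume that $z\le0$. By induction $\mathcal V^i=0$ for $i\ne-1$, so generically
$$\operatorname{Sp}(\mathcal V^{-1})=\mathcal R(\operatorname{CC}_K(F)).$$
The support of the right-hand side can meet the zero section over $H$ only if $H$ meets $Z(F)$. A general $H$ does not. So $\mathcal V^{-1}$ has no constant Jordan–Hölder factor. But $H^{-1}(\mathbb P,F)$ is a constant subsystem of $\mathcal V^{-1}$, so it vanishes.

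Finally, suppose that $Z(F)$ is empty. Theorem 3(c) for the map to a point gives $\chi(\mathbb P,F)=0$. Since the cohomology is concentrated in degree zero, it vanishes altogether. ∎

## Appendix. Existence of harmonic norms

We prove the existence part of Proposition 1; uniqueness is Proposition 1.5. An irreducible $L$ embeds in an absolutely irreducible local system over a finite extension of $K$. By Proposition 1.6, we may therefore assume that $L$ is absolutely irreducible, and we may enlarge $K$ freely.

### A.1. Local fields

**Theorem A.1** (Deng–Mese [DM, Ths. A and C]). *Let $K$ be a non-archimedean local field, $G$ a connected reductive $K$-group, and $\rho:\pi_1(U)\to G(K)$ a Zariski dense representation. There is a locally Lipschitz, $\rho$-equivariant pluriharmonic map from the universal covering of $U$ to the enlarged building of $G$.*

*Over a dense Zariski open set, this map locally takes values in an apartment. The $(1,0)$-differentials of its affine coordinates become, on a ramified covering, logarithmic forms with purely imaginary residues.*

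Let $\nu:U_1\to U$ be a finite étale Galois covering on which the Zariski closure $G$ of the monodromy is connected. The group $G$ is reductive, and after enlarging $K$ it is split. Its enlarged building maps equivariantly to the space of norms on $K^r$, sending apartments affinely to apartments [La, Th. 2.2.1].

Theorem A.1 thus gives a norm on $\nu^{-1}L$, and hence one on $L\subset\nu_*\nu^{-1}L$. This norm is locally Lipschitz on all of $U$. By Proposition 1.6, it is harmonic over a dense Zariski open set.

### A.2. Laurent series

Let $K=k((s))$, and let $\rho:\pi_1(U)\to\mathrm{GL}_r(K)$ be absolutely irreducible. We reduce to finite residue fields and take an ultralimit, in the manner of Parreau [Pa]. Step three adapts the argument with non-critical paths of [KNPS].

*Step one: approximation.* The group $\pi_1(U)$ is finitely presented. By Greenberg's approximation theorem [Gr], $\rho$ is an $s$-adic limit of representations over the fraction field of the henselization of $k[s]_{(s)}$. The Laurent coefficients of such a representation lie in a finitely generated subring of $k$.

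Let $i=(N,E)$ run over the pairs consisting of an integer and a finite subset of $k$. For each $i$, choose such a representation which agrees with $\rho$ modulo $s^N$ on a fixed symmetric set of generators. Choose a finitely generated subring containing its coefficients and $E$, and reduce modulo a maximal ideal. This gives a representation $\rho_i$ over a local field $K_i=k_i((s))$.

All limits below are taken along an ultrafilter containing the tails of this directed set. Given numbers $M_i\ge1$, let $K'$ be the ultralimit of the fields $(K_i,|\cdot|^{1/M_i})$, that is, bounded families modulo null ones. Let $L'$ be the $K'$-local system defined by $\lim\rho_i$. If $M=\lim M_i$ is finite, reduction of truncated series embeds $(K,|\cdot|^{1/M})$ in $K'$, and $L'=L\otimes_KK'$.

Choose elements $\gamma_m\in\pi_1(U)$ such that the $\rho(\gamma_m)$ form a basis of $M_r(K)$. For almost all $i$, the elementary matrices are combinations of the $\rho_i(\gamma_m)$ with uniformly bounded coefficients. In particular $\rho_i$ is absolutely irreducible, and Section A.1 provides a norm $\|\cdot\|_i$.

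*Step two: the limit.* Let $\sigma_{i,\ell}$ be the $\ell$-th elementary symmetric function of the spectral forms of $\|\cdot\|_i$. It is locally bounded on $U$, and logarithmic at general points of $D$ by (1.1). So it lies in the finite-dimensional space $H^0(X,\operatorname{Sym}^\ell\Omega^1(\log D))$. Fix norms on these spaces and take
$$M_i=\max\big(1,\ \max_\ell\|\sigma_{i,\ell}\|^{1/\ell}\big).$$

The spectral forms divided by $M_i$ then converge uniformly, as unordered $r$-tuples in the fibres of $T^*X(\log D)$. Call the limit $(\alpha_1,\dots,\alpha_r)$. Over a dense Zariski open set $U^\circ$, the $\alpha_j$ are locally holomorphic, and any two are either equal or nowhere equal. Each is closed, being a limit of averages of closed forms. Their $dz_\mu/z_\mu$-coordinates along $\{z_\mu=0\}$ are purely imaginary, since this is a closed condition. So they are tame.

On compact subsets of the universal covering, the functions $\log\|v\|_{i,x}$ are $O(M_i)$-Lipschitz, uniformly in $v$. At a base point, the $\rho_i(\gamma_m)$ therefore have operator norm $e^{O(M_i)}$, and so do the elementary matrices. After multiplication by a constant, the norm at this point is thus within a factor $e^{O(M_i)}$ of the standard norm. Hence
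$$\|v\|_x=\lim\|v_i\|_{i,x}^{1/M_i}$$
defines a norm on $L'$. Taking limits of bases shows that any two of the norms $\|\cdot\|_x$ have a common orthogonal basis.

*Step three: the limit is harmonic on $U^\circ$.* Near $x_0\in U^\circ$, write $\operatorname{Re}\alpha_j=dg_j$, with equal primitives for equal forms. Call a segment *ordered* if the derivatives of the $g_j$ along it are non-increasing in $j$, and are distinct for distinct $g_j$.

Choose a short segment $[P,Q]$ centred at $x_0$, in a general direction. After renumbering, it is ordered, and so are $[P,x]$ and $[x,Q]$ for $x$ near $x_0$. For an ordered segment $[A,B]$ and $0\neq w\in\wedge^\ell L'$, we have
$$\sum_{j>r-\ell}\big(g_j(B)-g_j(A)\big)\le\log\frac{\|w\|_B}{\|w\|_A}\le\sum_{j\le\ell}\big(g_j(B)-g_j(A)\big).\tag{A.2}$$
To see this, move the segment slightly into the harmonic locus of $\|\cdot\|_i$. There $\log\|w\|_i$ is locally a maximum of functions $u_I+\text{const}$, with $|I|=\ell$. Integrate its derivative and pass to the limit.

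Suppose that $\ell=r$, or that $g_\ell\ne g_{\ell+1}$. Then the upper bound in (A.2) is attained. Indeed, for almost all $i$, a single $u_I$ has the largest derivative along the segment. Let $w$ be the corresponding adapted basis vector at the starting point. Locally, $\log\|w\|_i-u_I$ is the maximum of a constant (possibly $-\infty$) and of strictly decreasing functions. It is constant initially, so it remains constant.

Let $(v_j)$ be a basis orthogonal at both $P$ and $Q$, ordered so that the numbers $b_j=\log(\|v_j\|_Q/\|v_j\|_P)$ are non-increasing. We have shown that
$$\sum_{j\le\ell}b_j\le\sum_{j\le\ell}\big(g_j(Q)-g_j(P)\big),$$
with equality at the end of each block of equal $g_j$. Since the $b_j$ are non-increasing, it follows that $b_j=g_j(Q)-g_j(P)$ for all $j$.

On $[P,Q]$, the vector $v_1\wedge\dots\wedge v_\ell$ therefore attains the upper bound in (A.2), and $v_{\ell+1}\wedge\dots\wedge v_r$ attains the lower bound in its degree. Both must then do the same on $[P,x]$ and on $[x,Q]$. Consequently
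$$\|v_1\wedge\dots\wedge v_\ell\|_x\,\|v_{\ell+1}\wedge\dots\wedge v_r\|_x=\|v_1\wedge\dots\wedge v_r\|_x .$$
So for every $\ell$, the spans of the first $\ell$ and of the last $r-\ell$ vectors are orthogonal at $x$. Hence $(v_j)$ is orthogonal at $x$, and $\log\|v_j\|_x=g_j(x)+\text{const}$. The norm is thus harmonic, with spectral forms $\alpha_j$.

*Step four: conclusion.* Suppose that $M=\infty$. Then the $\alpha_j$ are not all zero, by the choice of $M_i$. On the other hand, the entries of $\lim\rho_i$ have absolute value at most $1$. So the standard norm is a harmonic norm on $L'$ with vanishing spectral forms. This contradicts Proposition 1.5.

Hence $M$ is finite. The $M$-th power of the limit norm restricts to a harmonic norm on $L|_{U^\circ}$, by Proposition 1.6. ∎
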